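\documentclass[11pt,reqno]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=1in, bottom=1in, left=1.4in, right=1.4in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_2}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
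\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem*{thm*}{Theorem}
  \newtheorem{prop}[thm]{Proposition}
  \newtheorem{lem}[thm]{Lemma}
  \newtheorem{cor}[thm]{Corollary}
  \newtheorem*{cor*}{Corollary}

\title{Groups with infinitely many cohomological invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a finite $2$-group and a connected semisimple group, each of which has infinitely many mod $2$ cohomological invariants of a single degree over $\C$.  The finite group $G$ can be chosen so that an unramified cohomology group $H^n_{\nr}(\C(V)^G,\Z/2)$ of the field in Noether's problem is infinite.  It follows that the motivic cohomology of $BG$ can be infinite on the first line beyond the Beilinson--Lichtenbaum range.  The proof transfers unramified classes from a projective variety to a classifying space and detects them by reduction modulo $2$.
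\end{abstract}

The mod $p$ cohomology of the classifying space of a complex linear algebraic group is finite in each degree, and much of its structure theory rests on finite generation.  In algebraic geometry, finiteness is a harder matter.  Hemminger carried the theorems of Quillen and of Henn, Lannes, and Schwartz over to the mod $p$ Chow ring of $BG$ \cite{Hemminger21}, and he had to do so without any Noetherian hypothesis.  As he recalls, Totaro had found infinite groups $CH^i(BG)/p$ over suitable non-closed fields \cite{Totaro16a}, which raised the problem of what finiteness remains over an algebraically closed field.  See \cite[Chapter 18]{Totaro14} for related questions.

The mod $p$ Chow ring is the edge $i=j$ of the Bloch--Ogus cohomology $H^i(BG,\cH^j)$.  This paper is about the opposite edge $i=0$, for $p=2$.  A \emph{cohomological invariant} of degree $n$ of a group $G$ over $k$ is a natural transformation
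$$H^1(F,G)\rightarrow H^n(F,\Z/2)$$
of functors on fields $F\supseteq k$ \cite{GMS03}.  The discriminant and the Hasse invariant of a quadratic form are the first examples.  These invariants form a group $\Inv^n_k(G)$, and Totaro identified it with $H^0(BG,\cH^n)$ \cite[Part I, Appendix C]{GMS03}.  If $V$ is a generically free representation of $G$, then $\Inv^n_k(G)$ contains the unramified cohomology $H^n_{\nr}(k(V)^G,\Z/2)$.  Unramified cohomology is the obstruction used by Saltman and Bogomolov in degree $2$, and by Peyre in degree $3$, to give counterexamples to Noether's problem over $\C$ (\cite{Saltman84}, \cite{Bogomolov87}, \cite{Peyre08}).

Are these groups finite when $k$ is algebraically closed?  For $n\le 3$ they are, by the Bloch--Ogus spectral sequence and the finite generation of $CH^2BG$.  Finiteness also holds in the computations of \cite{GMS03} and \cite{Guillot07}.  We show that it fails in general.  Let $k$ be an algebraically closed field of characteristic zero.

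\begin{thm*}[see Theorem \ref{thm:main}]
\leavevmode
\begin{enumerate}[a)]
\item There are a finite $2$-group $G$ and an integer $n$ such that $H^n_{\nr}(k(V)^G,\Z/2)$ is infinite for every faithful representation $V$.  In particular, $\Inv^n_k(G)$ is infinite.
\item There are a connected semisimple group $H$ and an integer $n$ such that $\Inv^n_k(H)$ is infinite.
\end{enumerate}
\end{thm*}

The group $G$ is a subgroup of a product of dihedral groups of order $8$, and $H$ is a central quotient of a product of copies of $SL_2$.  Thus the ring of cohomological invariants need not be finitely generated, and the invariants that come from group cohomology can have infinite index in it.

By the Beilinson--Lichtenbaum conjecture, proved by Voevodsky, the motivic cohomology group $H^a(BG,\Z/2(b))$ embeds in \'etale cohomology for $a\le b+1$, and so it is finite in that range.  The range cannot be enlarged.

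\begin{cor*}[see Corollary \ref{cor:motivic}]
For each of the two groups above, $H^{n+1}(-,\Z/2(n-1))$ of the classifying space over $k$ is infinite.
\end{cor*}

The first complex varieties with infinite unramified cohomology modulo a prime were found by Schoen \cite{Schoen02}, using a method of Bloch and Esnault \cite{BE96}.  Totaro treated the prime $2$ \cite{Totaro16b}, and Scavia gave examples over $\Qb$ for all primes greater than $5$ \cite{Scavia23}.  Their examples are abelian threefolds, and the proofs use a holomorphic $3$-form, whereas $V/G$ is unirational.  In another direction, Bogomolov and Tschinkel showed that over the algebraic closure of a finite field, each individual unramified class is induced from a quotient of a product of projective spaces by a finite group \cite{BT17}.  There the group depends on the class.  Our main step is to find one group that accounts for infinitely many classes at once.

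Let $X$ be a $d$-dimensional projective variety over $\Q$, and let $\xi$ be a generically smooth, geometrically irreducible component of a reduction of $X$ modulo $2$.  A class in $H^d_{\nr}(\Qb(X),\Z/2)$ specializes to a logarithmic $d$-form at $\xi$.  Write $H^d_{\nr}(X)_\xi$ for the quotient of $H^d_{\nr}(\Qb(X),\Z/2)$ by the classes whose Galois conjugates all specialize to zero.

\begin{thm*}[see Theorem \ref{thm:transfer}]
There are a finite $2$-group $G$, a split semisimple group $H$, and an integer $n$ such that the $\Gal(\Qb/\Q)$-module $H^d_{\nr}(X)_\xi$ is a subquotient of both $\Inv^n_{\Qb}(G)$ and $\Inv^{n+4}_{\Qb}(H)$.
\end{thm*}

For the proof, we map a vector bundle over $X$ birationally onto a subvariety $Z$ of codimension $2$ in an affine space with coordinates $u_1,\dots,u_m$.  We find finitely many polynomials $\sigma_\ell$ in the square classes of $u_j$ and $1-u_j$ that annihilate, on $Z$, \emph{every} class $\alpha$ of degree $d$ coming from $X$.  Each unramified $\alpha$ then gives classes $b_\ell$ over $\Qb(u_1,\dots,u_m)$ whose residues are proportional to the $\sigma_\ell$.  The sum $\sum b_\ell s_\ell$ has no residues as soon as $\sum\sigma_\ell s_\ell=0$.  This last relation does not involve $\alpha$, so a single group can impose it.

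Several ideas here are borrowed.  Making a class on a rational variety unramified by killing its residues goes back to Artin--Mumford and Colliot-Th\'el\`ene--Ojanguren (\cite{AM72}, \cite{CTO89}).  Encoding relations between symbols in a central extension is the method of \cite{Saltman84}, \cite{Bogomolov87}, and \cite{Peyre08}, and our finite group is modeled on the $W$-groups of Min\'a\v{c} and Spira \cite{MS96}.  Combining a Galois action with reduction modulo the coefficient prime is the method of \cite{BE96}.  The variety $X$ that we use is a fiber product of elliptic surfaces, whose fibers with complex multiplication supply the classes, as in \cite{Schoen02}.

The construction uses quadrics in an essential way, and we do not treat odd primes.  The degree $n$ that it produces is large, and we have not tried to minimize it.

Section \ref{sec:reduction} collects what we need about Milnor $K$-theory in residue characteristic $2$.  Section \ref{sec:threefold} gives a threefold for which $H^3_{\nr}(X)_\xi$ is infinite.  The classes $b_\ell$ are constructed in Section \ref{sec:affine}, and the groups and their invariants in Section \ref{sec:invariants}.  Section \ref{sec:infinite} deduces the infiniteness theorems.

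\section{Notation}
\label{sec:notation}

All Milnor $K$-groups are taken modulo $2$, and we write $K_n(F)$ for $K^M_n(F)/2$.  The ring $K_*(F)$ is commutative, and $\{a,a\}=0$ when $-1$ is a square.  In characteristic zero we identify $K_n(F)$ with $H^n(F,\Z/2)$ \cite{Voevodsky03}.  A class over a field $F\supseteq k$ is \emph{unramified} if its residue vanishes at every discrete valuation of rank one that is trivial on $k$.

We fix a valuation $v$ of $\Qb$ above $2$.  Its value group is $\Q$ and its residue field is $\Fb$.  Let $\Gamma=\Gal(\Qb/\Q)$.  If $G$ is defined over $\Q$, then $\Gamma$ acts on $\Inv^n_{\Qb}(G)$: the value of $\tau a$ on a field $\iota\colon\Qb\to F$ is the value of $a$ on $\iota\tau\colon \Qb\to F$.

For a smooth scheme $Y$ over a field, or a localization of one, the Gersten complex is
$$C^i(Y,K_n)=\bigoplus_{y\in Y^{(i)}}K_{n-i}(\kappa(y)),$$
with differential $\partial$ and cohomology $A^i(Y,K_n)$.  We use its standard properties from \cite{Rost96}: localization, homotopy invariance, linearity of $\partial$ over symbols of global units, birational invariance of $A^0$ for smooth proper varieties, and vanishing of $A^i$ for $i>0$ when $Y$ is local.

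In characteristic zero, a symbol $\Pi=\{a_1,\dots,a_e\}$ determines the Pfister form $\pi=\pf{a_1,\dots,a_e}$ up to isometry.  The following are equivalent: $\Pi=0$; $\pi$ is isotropic; $\pi$ is hyperbolic.  Moreover, $\Pi\{c\}=0$ if and only if $c\pi\cong\pi$, and this holds for every nonzero value $c$ of $\pi$ (\cite{EL72}, \cite[Chapter X]{Lam05}).  For $e=0$ we set $\Pi=1$ and $\pi=\langle1\rangle$.

\section{Milnor \texorpdfstring{$K$}{K}-theory and reduction modulo 2}
\label{sec:reduction}

For a field $\kappa$ of characteristic $2$, there is a ring homomorphism $\dlog\colon K_*(\kappa)\to\Omega^*_\kappa$ with $\dlog\{a\}=da/a$.

\begin{lem}\label{lem:regular}
Let $y$ be a point of codimension one on a smooth variety $Y$ over $\Fb$.  If $b\in K_n(\Fb(Y))$ has zero residue at $y$, then $\dlog b$ is regular at $y$.
\end{lem}

\begin{proof}
Let $f$ be a uniformizer, and write $b=b_0+\{f\}b_1$, where $b_0$ and $b_1$ are sums of symbols of units.  The residue of $b$ is the reduction of $b_1$.  If it vanishes, then $\dlog b_1$ lies in the ideal of $\Omega^*_{Y,y}$ generated by $f$ and $df$, so $(df/f)\wedge\dlog b_1$ is regular.
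\end{proof}

Let $F$ be a valued field with value group $\Q$ and residue field $\kappa$ of characteristic $2$.  Every square class of $F$ contains a unit, and there is a ring homomorphism
$$\spe\colon K_*(F)\rightarrow\Omega^*_\kappa,\qquad \spe\{a\}=d\bar a/\bar a\quad\text{for units }a.$$
The Steinberg relation for $a+b=1$ is respected for the following reasons.  If $a$ and $b$ are units, then $d\bar a\wedge d\bar b=0$.  Otherwise one of $a$, $b$, $a/b$ is a unit with residue $1$.

By a \emph{model} we mean a pair $(\cX,\xi)$ of the following kind.  The scheme $\cX$ is integral, projective and flat over $\Z$, with geometrically integral generic fiber $X$.  The point $\xi$ is the generic point of a geometrically irreducible component of $\cX_{\F_2}$, and $\cX$ is smooth over $\Z$ at $\xi$.  Then $\xi$ and $v$ define a valuation of $\Qb(X)$ with value group $\Q$, whose specialization map we call $\spe_\xi$.  With $d=\dim X$, we put
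$$H^d_{\nr}(X)_\xi=H^d_{\nr}(\Qb(X),\Z/2)\big/\{\alpha\mid\spe_\xi(\tau\alpha)=0\text{ for all }\tau\in\Gamma\}.$$
Each element of this $\Gamma$-module is fixed by an open subgroup.

\begin{lem}\label{lem:chain-map}
Let $L\subset\Qb$ be a number field, $\fo$ the valuation ring of $v$ in $L$, $\varpi$ a uniformizer, and $\F$ the residue field.  For a smooth $\fo$-scheme $Y$, there is a map of complexes
$$C^\bullet(Y_L,K_n)\rightarrow C^\bullet(Y_{\F},K_n),\qquad c\mapsto\bar c,$$
that commutes with multiplication by symbols of units on $Y$.  Suppose that $c$ is supported at one point, and that the closure of this point is smooth over $\fo$ at a generic point $\zeta$ of its special fiber.  Then $\dlog\bar c_\zeta$ is the specialization at $\zeta$ of the image of $c$ over $\Qb$.
\end{lem}

\begin{proof}
The Gersten complex of Milnor $K$-theory is a complex for every excellent scheme \cite[Proposition 1]{Kato86}.  Let $\delta$ be the component of the differential for $Y$ that goes from the generic fiber to the special fiber.  As the differential has square zero, $\delta$ commutes with the differentials of the two fibers.  Set $\bar c=\delta(\{\varpi\}c)$.  Linearity over units follows from the corresponding property of residues and the projection formula for norms.

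In the last statement, $\bar c_\zeta$ is the residue of $\{\varpi\}c$ for a discrete valuation with uniformizer $\varpi$.  The claim is clear when $c$ is a symbol of units.  When $c$ is $\{\varpi\}$ times such a symbol, both sides vanish: $\{\varpi,\varpi\}=\{\varpi,-1\}$ has trivial residue, and $\varpi$ is a square in $\Qb$.
\end{proof}

The next lemma is a form of Kato's description of the last step of the unit filtration on Milnor $K$-theory \cite{Kato82}.  We include a proof because our valuations are not discrete.

\begin{lem}\label{lem:kato}
Let $F\supseteq\Qb$ be a henselian field whose valuation extends $v$, with value group $\Q$ and residue field $\kappa$.  For $a\in\kappa$, the class $[a]=\{1+4\tilde a\}\in K_1(F)$ does not depend on the lift $\tilde a$ of $a$.
\begin{enumerate}[a)]
\item There is an additive map $\lambda\colon\Omega^n_\kappa\to K_{n+1}(F)$ such that $\lambda(a\spe(b))=[a]\,b$ for all $a\in\kappa$ and $b\in K_n(F)$.
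\item Let $t_1,\dots,t_n$ be units.  Suppose that $\kappa$ is a rational function field in the independent variables $a,\bar t_1,\dots,\bar t_n$ over some subfield.  Then $[a]\{t_1,\dots,t_n\}\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fm$ be the maximal ideal.  By Hensel's lemma, $1+4\fm$ consists of squares, so $[a]$ is well defined and additive in $a$.  The form $q=X^2+XY-\tilde aY^2$ is isometric to $\pf{1+4\tilde a}$.  Taking $X=1$ and using Hensel's lemma again, we see that $q$ represents every element of $1+\fm$.  Hence
$$a\otimes b_1\otimes\dots\otimes b_n\mapsto[a]\{\tilde b_1,\dots,\tilde b_n\}$$
is well defined on $\kappa\otimes(\kappa^\times)^{\otimes n}$.  By \cite[Lemma 4.2]{BK86}, the kernel of the surjection from this group to $\Omega^n_\kappa$ is generated by the tensors with $b_i=b_j$ for some $i\ne j$, together with certain sums of tensors $a\otimes a\otimes b_2\otimes\dots\otimes b_n$.  Tensors of the first kind map to zero.  So does each tensor of the second kind, because $\{1+4\tilde a,\tilde a\}=\{1+4\tilde a,-4\tilde a\}=0$.  This proves (a).

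The symbol in (b) corresponds to the form $\bigoplus_{I}(\prod_{i\in I}t_i)\,q$, where $I$ runs over the subsets of $\{1,\dots,n\}$.  Write $\kappa=\kappa'(a)(\bar t_1,\dots,\bar t_n)$.  The form $X^2+XY+aY^2$ is anisotropic over $\kappa'(a)$.  Comparing leading monomials in the $\bar t_i$ shows that the reduction of the whole form is anisotropic over $\kappa$.  Therefore the form is anisotropic over $F$.
\end{proof}

\section{A threefold with infinite unramified cohomology}
\label{sec:threefold}

For $\mu\neq0,1/64$, let $E_\mu$ be the elliptic curve
$$y^2+xy=x^3+\mu x,\qquad j(E_\mu)=\frac{(1-48\mu)^3}{\mu^2(1-64\mu)}.$$
The point $P=(0,0)$ has order $2$, and $x$ has divisor $2P-2O$.  Away from characteristic $2$, the equation can be written as $y^2=x(x^2+x/4+\mu)$.

Consider the affine $\Z$-scheme with coordinates $t^{\pm1},x_1,y_1,x_2,y_2$ defined by
$$y_i^2+x_iy_i=x_i^3+(t+t^{-1})x_i\qquad(i=1,2).$$
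It is flat over $\Z$ with geometrically integral fibers.  Let $\cX$ be its closure in a projective space, and let $\xi$ be the generic point of the affine fiber over $\F_2$.  The functions $t,x_1,x_2$ are \'etale coordinates at $\xi$, so $(\cX,\xi)$ is a model.

\begin{prop}\label{prop:threefold}
For this model, no open subgroup of $\Gamma$ acts trivially on $H^3_{\nr}(X)_\xi$.  In particular, $H^3_{\nr}(X)_\xi$ is infinite.
\end{prop}

Call $c\in\Qb^\times$ \emph{special} if $\mu=c+c^{-1}$ is not $0$ or $1/64$, and $E_\mu$ has an endomorphism $\psi$ whose kernel and image on $E_\mu[2]$ are both $\langle P\rangle$.  If $c$ is special, so is $c^{-1}$.  For $c,c'$ special, let
$$\alpha(c,c')=\Big\{\frac{t-c}{t-c'},x_1,x_2\Big\}\in K_3(\Qb(X)).$$

\begin{lem}\label{lem:alpha}
The class $\alpha(c,c')$ is unramified, and $\spe_\xi\alpha(c,c^{-1})\ne0$.
\end{lem}

\begin{proof}
Let $E=E_\mu$ with $\mu=c+c^{-1}$.  The class $\{x\}$ extends to a class $\chi$ in $H^1_{\et}(E,\Z/2)=\Hom(E[2],\Z/2)$ with kernel $\langle P\rangle$.  Complete $\chi$ to a basis $\chi,\chi'$.  The Poincar\'e bundle on $E\times E$ has first Chern class $\chi\otimes\chi'+\chi'\otimes\chi$ modulo $2$.  We have $\psi^*\chi=0$ and $\psi^*\chi'=\chi$.  Pulling back by $\psi\times\operatorname{id}$ shows that $\chi\otimes\chi$ is the Chern class of a line bundle, so it vanishes at every field-valued point of $E\times E$.  The same holds for $c'$.

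Let $w$ be a discrete valuation of $\Qb(X)$ over $\Qb$, and put $f=(t-c)/(t-c')$.  If $w$ is centered at a closed point of the projective $t$-line other than $c$ or $c'$, then $f$ is a square in the completion, and the residue vanishes.  Otherwise $w$ has a center on the family of abelian surfaces over the locus of good reduction, and $\{x_1,x_2\}$ extends to the \'etale class $\chi\otimes\chi$ on that family.  The residue is then $w(f)$ times the restriction of $\chi\otimes\chi$ to the residue field.  If $w$ is trivial on $\Qb(t)$, then $w(f)=0$.  If $w$ lies over $c$ or $c'$, then the restriction is zero by the previous paragraph.

The curve $E_\mu$ has complex multiplication, so $j(E_\mu)$ is an algebraic integer.  The formula for $j$ then gives $v(\mu)\le0$.  If $c$ and $c^{-1}$ had the same reduction in $\mathbb{P}^1(\Fb)$, it would be $1$, and we would have $v(\mu)>0$.  So the reductions differ, and a constant multiple of $(t-c)/(t-c^{-1})$ reduces to a rational function $\bar f$ of degree one in $t$.  Hence $\spe_\xi\alpha(c,c^{-1})=\dlog\{\bar f,x_1,x_2\}\ne0$.
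\end{proof}

\begin{lem}\label{lem:special}
For every number field $L$, there are a special $c$ and an element $\tau\in\Gal(\Qb/L)$ with $\tau c=c^{-1}$.
\end{lem}

\begin{proof}
Let $q\equiv1\pmod4$ be a large prime that splits completely in $L$.  By Weil's bound for character sums, there are $q/8+O(\sqrt q)$ elements $\bar\mu\in\F_q$ such that $\bar\mu$ is a nonzero square while $1-64\bar\mu$ and $\bar\mu^2-4$ are nonsquares.  Choose one.

Since $1-64\bar\mu$ is a nonsquare, $P$ is the only rational point of order $2$ on $E_{\bar\mu}$.  Thus $\operatorname{Frob}-1$ has kernel and image $\langle P\rangle$ on $E_{\bar\mu}[2]$.  The isogenous curve
$$E_{\bar\mu}/\langle P\rangle\colon\quad y^2=x(x^2-x/2+1/16-4\bar\mu)$$
has full rational $2$-torsion, because its quadratic factor has discriminant $16\bar\mu$.  So $4$ divides $\#E_{\bar\mu}(\F_q)$.  As $4$ does not divide $q+1$, the curve $E_{\bar\mu}$ is ordinary.

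The point $P$ and all endomorphisms of $E_{\bar\mu}$ lift to its canonical lift over $\Z_q$ \cite[Chapter V, Section 3]{Messing72}.  Write this lift as $y^2=x(x^2+ax+b)$ with $P=(0,0)$.  Over $\Qb_q$ it is isomorphic, together with $P$, to $E_\mu$ for $\mu=b/16a^2\in\Z_q$, and $\mu$ reduces to $\bar\mu$.  The number $\mu$ is algebraic because $E_\mu$ has complex multiplication.  Fix an embedding $\Qb\subset\Qb_q$.  The roots $c,c^{-1}$ of $t^2-\mu t+1$ are special.  They are exchanged by some element of $\Gal(\Qb_q/\Q_q)$, since $\mu^2-4$ is not a square in $\Q_q$.  This element fixes $L\subset\Q_q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:threefold}]
Fix a special $c_0$.  Given a number field $L$ containing $c_0$, take $c$ and $\tau$ as in Lemma \ref{lem:special}.  Then
$$\tau\alpha(c,c_0)+\alpha(c,c_0)=\alpha(c,c^{-1}),$$
which is nonzero in $H^3_{\nr}(X)_\xi$ by Lemma \ref{lem:alpha}.
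\end{proof}

\section{Construction of classes on affine space}
\label{sec:affine}

In this section and the next, $(\cX,\xi)$ is any model, $d=\dim X$, and $r=d+2$.  The goal of this section is Proposition \ref{prop:detection}.

Let $R=S/I$ be the homogeneous coordinate ring of $\cX$, where $S$ is a polynomial ring over $\Z$.  Choose $N\ge1$ so that $I$ is generated in degrees at most $N$, and so that for all $i\ge N$ and $j>0$,
$$R_i\otimes\F_2=H^0(\cX_{\F_2},\cO(i)),\qquad H^j(\cX_{\F_2},\cO(i))=0.$$
For $a\in R_N$, let $a^{(i)}\in R_N^r$ be the vector with $a$ in position $i$ and zeros elsewhere.  Any $r$ vectors in $R_N^r$ have a determinant in $R_{rN}$.

Choose vectors $w_1,\dots,w_m\in R_N^r$, defining a map $\varphi\colon\Z^m\to R_N^r$ with $\varphi(e_j)=w_j$, such that:
\begin{enumerate}[(i)]
\item the list contains $a^{(i)}$ and $a^{(i)}+b^{(i')}$ for all monomials $a,b$ of degree $N$ and all $i\ne i'$;
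\item for each $j$ there is $j'\ne j$ with $w_{j'}=-w_j$;
\item $\ker\varphi$ is generated by vectors in $\{0,1\}^m$.
\end{enumerate}
To do this, start from the vectors in (i), and choose generators for the relations among them, with coefficients at most $c\geq 1$ in absolute value.  Then list $c$ copies of each vector and $c$ copies of its negative.  The kernel of $\varphi$ is generated by lifts of the chosen relations to $\{0,1\}^m$, together with the vectors $e_j+e_{j'}$ that pair a copy of a vector with a copy of its negative.

Let $u_1,\dots,u_m$ be the coordinates on $\Aff^m$, and let $W=(\Aff^1-\{0,1\})^m$.  Let $\cL$ be the finite set of pairs $\ell=(\epsilon,J)$ with
$$\epsilon\in\{0,1\}^m,\qquad J\subset\{1,\dots,m\},\quad|J|=r-1,\qquad\det\big(\varphi(\epsilon),(w_j)_{j\in J}\big)=0.$$
For such a pair, define a sum of symbols of units on $W$, of degree $m-r$, by
$$\sigma_\ell=\sum_{j\notin J}\ \prod_{i\notin J\cup\{j\}}\{u_i-\epsilon_i\}.$$
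Let $\theta_\ell=\dlog\sigma_\ell$, a regular form on $W_{\Fb}$, and let $e_J=\bigwedge_{j\in J}e_j$.  Identify $e_j$ with $\partial/\partial u_j$.  For every $r$-form $\omega$, expanding the product gives
\begin{equation}\label{eq:wedge}
\theta_\ell\wedge\omega=\omega\big((u-\epsilon)\wedge e_J\big)\,\frac{du_1\wedge\dots\wedge du_m}{\prod_{i\notin J}(u_i-\epsilon_i)}.
\end{equation}

Finally, consider the incidence scheme
$$\cZ=\{(x,u)\in\cX\times\Aff^m\mid\varphi(u)(x)=0\}.$$
It is a vector bundle of rank $m-r$ over $\cX$, so its fibers over $\Z$ have dimension $m-2$.  The projection $h\colon\cZ\to\Aff^m_\Z$ is proper.  Let $\zeta$ be the image under $h$ of the generic point of the fiber of $\cZ$ over $\xi$.

\begin{lem}\label{lem:incidence}
The point $\zeta$ lies in $W$, and $h$ is a closed immersion over a neighborhood of $\zeta$.
\end{lem}

\begin{proof}
By (ii), every fiber of $\cZ\to\cX$ contains a line on which $u_j$ is nonconstant.  This gives the first claim.

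Choose an $\Fb$-point $x$ in the closure of $\xi$ at which $\cX$ is smooth, and let $\cZ_x$ be the fiber over $x$.  The map $\varphi$ is onto and $\cO(N)$ is very ample.  So for each $x'\neq x$, the vanishing of $\varphi(u)$ at $x'$ imposes $r$ independent conditions on $u\in\cZ_x$.  For the same reasons, the derivative of $\varphi(u)$ at $x$ can be prescribed arbitrarily.  Since $r>d$, a general $u\in\cZ_x$ has $h^{-1}(u)$ equal to a single reduced point.  As $h$ is proper, it is finite over a neighborhood of $u$, and by Nakayama's lemma it is a closed immersion over a smaller one.  That neighborhood contains $\zeta$.
\end{proof}

In particular, $Z=h(\cZ_{\Qb})$ is a subvariety of codimension $2$ in $\Aff^m_{\Qb}$ that meets $W$, and $\Qb(Z)$ is purely transcendental over $\Qb(X)$.  The next two lemmas describe the behavior of the $\sigma_\ell$ on the image of $h$ and away from it.

\begin{lem}\label{lem:annihilate}
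For all $\alpha\in K_d(\Qb(X))$ and $\ell\in\cL$, we have $\sigma_\ell\,\alpha=0$ in $K_*(\Qb(Z))$.
\end{lem}

\begin{proof}
Let $F=\Qb(X)$ and $\ell=(\epsilon,J)$.  After trivializing $\cO(N)$ at the generic point of $X$, the $w_j$ become vectors spanning $F^r$.  By the definition of $\cL$, there is a nonzero linear form on $F^r$ that kills $\varphi(\epsilon)$ and the $w_j$ for $j\in J$.  Let $c_j\in F$ be its value on $w_j$, and put $a_j=u_j-\epsilon_j\in\Qb(Z)^\times$.  The set $T=\{j\mid c_j\ne0\}$ is nonempty and disjoint from $J$.  Since $\sum u_jw_j=0$ over $\Qb(Z)$, we get
$$\sum_{j\in T}c_ja_j=0.$$
Fix $j_0\in T$.  A symbol whose entries add up to $1$ vanishes \cite[Lemma 1.3]{Milnor70}, and $-1$ is a square, so
$$\prod_{j\in T-\{j_0\}}\{c_ja_j/c_{j_0}a_{j_0}\}=0.$$
The field $F$ has cohomological dimension $d$, so $\alpha\{c_j\}=0$ for all $j\in T$.  Therefore $\alpha\prod_{j\in T-\{j_0\}}\{a_j/a_{j_0}\}=0$.  This product divides $\sigma_\ell=\prod_{j\notin J\cup\{j_0\}}\{a_j/a_{j_0}\}$.
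\end{proof}

\begin{lem}\label{lem:span}
Let $\kappa$ be a field of characteristic $2$, and let $u\in\kappa^m$ be a point outside the image of $h$.  Then the elements $(u-\epsilon)\wedge e_J$, for $(\epsilon,J)\in\cL$, span $\Lambda^r\kappa^m$.
\end{lem}

\begin{proof}
Let $M$ be the quotient of $\Lambda^r\Z^m$ by the elements $\epsilon\wedge e_J$ with $(\epsilon,J)\in\cL$.  We first show that $\det\colon M\to R_{rN}$ is an isomorphism.

By (iii), $M$ is a quotient of $\Lambda^r(R_N^r)$.  Taking $\epsilon=e_j$ shows that the wedge of any $r$ of the vectors $w_j$ vanishes in $M$ if their determinant is zero.  In particular, $a_1^{(i_1)}\wedge\dots\wedge a_r^{(i_r)}$ vanishes if two upper indices agree.  So we have a surjection
$$S_N^{\otimes r}\rightarrow M,\qquad a_1\otimes\dots\otimes a_r\mapsto a_1^{(1)}\wedge\dots\wedge a_r^{(r)}.$$
Suppose that $a,b,a',b'$ are monomials of degree $N$ with $ab'=a'b$.  For any monomials $a_3,\dots,a_r$ of degree $N$, the vectors
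$$a^{(1)}+b^{(2)},\quad a'^{(1)}+b'^{(2)},\quad a_3^{(3)},\ \dots,\ a_r^{(r)}$$
have determinant zero.  Expanding their wedge shows that $a\otimes b'\otimes a_3\otimes\cdots$ and $a'\otimes b\otimes a_3\otimes\cdots$ have the same image in $M$.  The same holds for any two positions.  Such exchanges connect any two factorizations of a monomial into $r$ monomials of degree $N$, so the surjection factors through $S_{rN}$.  It kills $I_NS_{(r-1)N}=I_{rN}$.  The resulting surjection $R_{rN}\to M$ has $\det$ as a left inverse, which proves the claim.

Now $(0,J)\in\cL$ for every $J$.  So the span in the lemma contains $u\wedge\Lambda^{r-1}\kappa^m$, and hence also every $\epsilon\wedge e_J$ with $(\epsilon,J)\in\cL$.  Write $\varphi(u)=(f_1,\dots,f_r)$.  The image of $u\wedge\Lambda^{r-1}\kappa^m$ in $M\otimes\kappa=R_{rN}\otimes\kappa$ contains $\sum f_i\,(R_{(r-1)N}\otimes\kappa)$.  It remains to see that this sum is everything.

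The $f_i$ have no common zero on $\cX_\kappa$, so their Koszul complex
$$0\rightarrow\cO\rightarrow\cO(N)^r\rightarrow\dots\rightarrow\cO((r-1)N)^r\rightarrow\cO(rN)\rightarrow0$$
is exact.  Its last map is onto on global sections provided that $H^i(\cX_\kappa,\cO((r-1-i)N))=0$ for $1\le i\le r-1$.  For $i\le r-2$ this holds by the choice of $N$, and for $i=r-1$ it holds because $r-1>d$.
\end{proof}

Let $F_0=\Qb(u_1,\dots,u_m)$.  For $\alpha\in K_d(\Qb(X))$, let $\alpha_Z\in C^2(W_{\Qb},K_r)$ be the image of $\alpha$ in $K_d(\Qb(Z))$, placed at the generic point of $Z$.  Define $\cP$ to be the group of triples $(\alpha,g,b)$ with
$$\alpha\in H^d_{\nr}(\Qb(X),\Z/2),\qquad g\in C^1(W_{\Qb},K_r),\qquad b=(b_\ell)\in K_m(F_0)^{\cL},$$
that satisfy, in the Gersten complexes of $W_{\Qb}$,
\begin{equation}\label{eq:triple}
\partial g=\alpha_Z,\qquad\partial b_\ell=\sigma_\ell\,g\quad\text{for all }\ell\in\cL.
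\end{equation}
Since $Z$ and the $\sigma_\ell$ are defined over $\Q$, the group $\Gamma$ acts on $\cP$.  Give $F_0$ the Gauss valuation extending $v$, with residue field $\kappa_0=\Fb(u_1,\dots,u_m)$.

\begin{prop}\label{prop:detection}
\leavevmode
\begin{enumerate}[a)]
\item Every $\alpha\in H^d_{\nr}(\Qb(X),\Z/2)$ belongs to a triple $(\alpha,g,b)\in\cP$.
\item Let $(\alpha,g,b)\in\cP$.  If there is $\omega\in\Omega^r_{\kappa_0}$ with $\spe(b_\ell)=\theta_\ell\wedge\omega$ for all $\ell$, then $\spe_\xi(\alpha)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Proof of (a).}  For smooth $Y$, the localization sequence for $Y\times(\Aff^1-\{0,1\})\subset Y\times\Aff^1$ is split by multiplication by $\{u\}$ and $\{u-1\}$.  By homotopy invariance and induction on $m$, we get $A^i(W_{\Qb},K_*)=0$ for $i>0$.  The pullback of $\alpha$ to $\Qb(Z)$ is unramified, so $\partial\alpha_Z=0$, and hence $g$ exists.  By Lemma \ref{lem:annihilate}, $\partial(\sigma_\ell g)=\sigma_\ell\alpha_Z=0$, and hence $b_\ell$ exists.

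\emph{Proof of (b).}  The triple and the equations (\ref{eq:triple}) descend to a number field.  Apply Lemma \ref{lem:chain-map}, extend scalars to $\Fb$, and restrict to the local scheme $Y$ of $W_{\Fb}$ at the point over $\zeta$, which we again call $\zeta$.  The scheme $Y$ is regular of dimension $2$.  We obtain cochains on $Y$ with
$$\partial\bar g=\bar\alpha,\qquad\partial\bar b_\ell=\sigma_\ell\,\bar g,\qquad\dlog\bar b_\ell=\theta_\ell\wedge\omega.$$
Here $\bar\alpha\in K_d(\kappa(\zeta))$.  By Lemmas \ref{lem:chain-map} and \ref{lem:incidence}, $\dlog\bar\alpha$ is the pullback of $\spe_\xi(\alpha)$ along a purely transcendental extension.  So it suffices to show that $\dlog\bar\alpha=0$.

We will use the following observation.  Let $y$ be a point of codimension one in $Y$, and let $\omega'$ be a rational $r$-form.  If $\theta_\ell\wedge\omega'$ is regular at $y$ for all $\ell$, then $\omega'$ is regular at $y$.  Indeed, $y$ lies outside the image of $h$, which has codimension at least $2$.  By (\ref{eq:wedge}) and Lemma \ref{lem:span}, the map of free modules $\Omega^r\to(\Omega^m)^{\cL}$ given by the $\theta_\ell$ is injective on the fiber at $y$, so it is split injective over $\cO_{Y,y}$.

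Let $f_1,f_2$ generate the maximal ideal $\fm$ of $Y$.  Lift $\bar\alpha$ to a sum $\beta$ of symbols of units on $Y$.  Then
$$\partial(\{f_1,f_2\}\beta)=g_1+g_2,$$
where $g_i$ is supported on the divisor $f_i=0$, and $\partial g_1=\bar\alpha$.  Since $A^1(Y,K_r)=0$, we can write $\bar g=g_1+\partial c$ with $c\in K_r(\kappa_0)$.  Then
$$\partial(\bar b_\ell+\sigma_\ell c)=\sigma_\ell g_1,\qquad\partial\big(\bar b_\ell+\sigma_\ell c+\sigma_\ell\{f_1,f_2\}\beta\big)=\sigma_\ell g_2.$$
Set
$$\omega_1=\omega+\dlog c,\qquad\omega_2=\omega_1+\dlog(\{f_1,f_2\}\beta).$$
By Lemma \ref{lem:regular} and the observation, $\omega_i$ is regular at every point of codimension one other than $f_i=0$.  As $Y$ is normal, $\omega_i\in\Omega^r_Y[1/f_i]$.  Thus
$$\frac{df_1\wedge df_2\wedge\dlog\beta}{f_1f_2}\in\Omega^r_Y[1/f_1]+\Omega^r_Y[1/f_2].$$
The annihilator of $1/f_1f_2$ in $\cO_Y[1/f_1f_2]/(\cO_Y[1/f_1]+\cO_Y[1/f_2])$ is $\fm$.  Since $\Omega^r_Y$ is free, it follows that $df_1\wedge df_2\wedge\dlog\beta\in\fm\,\Omega^r_Y$.  The sequence
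$$0\rightarrow\fm/\fm^2\rightarrow\Omega^1_Y\otimes\kappa(\zeta)\rightarrow\Omega^1_{\kappa(\zeta)}\rightarrow0$$
is exact because $\Fb$ is perfect, and so $\dlog\bar\alpha=0$.
\end{proof}

\section{Construction of the invariants}
\label{sec:invariants}

This section proves the following theorem.

\begin{thm}\label{thm:transfer}
Let $(\cX,\xi)$ be a model.  There are a subgroup $G$ of a finite product of dihedral groups of order $8$, a central quotient $H$ of a finite product of copies of $SL_2$ over $\Q$, and an integer $n$, such that the $\Gamma$-module $H^d_{\nr}(X)_\xi$ is a subquotient of both $\Inv^n_{\Qb}(G)$ and $\Inv^{n+4}_{\Qb}(H)$.
\end{thm}

We keep the notation of Section \ref{sec:affine}, and we will have $n=m+1$.  We begin with the field over which the invariants will be evaluated.  The two groups are then read off from the Milnor $K$-theory of that field.

\begin{lem}\label{lem:test-field}
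There are a field $F_1\supseteq F_0$ and elements $z_1,\dots,z_4$ and $s_\ell$ $(\ell\in\cL)$ of $F_1^\times$ such that:
\begin{enumerate}[a)]
\item $\sum_\ell\sigma_\ell\{s_\ell\}=0$ in $K_*(F_1)$;
\item $\{z_1,z_2,z_3,z_4\}\sum_\ell b_\ell\{s_\ell\}\ne0$ for every $(\alpha,g,b)\in\cP$ with $\spe_\xi(\alpha)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Psi^1,\dots,\Psi^q$ be a basis of the space of $\Psi\in\kappa_0^{\cL}$ with $\sum\Psi_\ell\theta_\ell=0$.  Let $F_1$ be the henselization of the rational function field $F_0(y_1,\dots,y_q,z_1,\dots,z_4)$ at the Gauss valuation.  In its residue field, put $a_\ell=\sum_iy_i\Psi^i_\ell$, and let $s_\ell=1+4\tilde a_\ell$.  By Lemma \ref{lem:kato}(a),
$$\sum\sigma_\ell\{s_\ell\}=\lambda\Big(\sum a_\ell\theta_\ell\Big)=0.$$

For (b), define $f_i\in\kappa_0$ by $\sum_\ell\Psi^i_\ell\spe(b_\ell)=f_i\dlog\{u_1,\dots,u_m\}$.  The wedge product $\Omega^{m-r}_{\kappa_0}\times\Omega^r_{\kappa_0}\to\Omega^m_{\kappa_0}$ is a perfect pairing.  So the $\Psi^i$ span the annihilator of the image of the linear map $\omega\mapsto(\theta_\ell\wedge\omega)_\ell$.  By Proposition \ref{prop:detection}(b), $(\spe(b_\ell))_\ell$ is not in this image, so some $f_i$ is nonzero.  The residue field of $F_1$ therefore has a system of independent variables in which that $y_i$ is replaced by $a=\sum_jf_jy_j$.  By Lemma \ref{lem:kato}(a),
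$$\{z_1,\dots,z_4\}\sum b_\ell\{s_\ell\}=[a]\{z_1,\dots,z_4,u_1,\dots,u_m\},$$
and this is nonzero by Lemma \ref{lem:kato}(b).
\end{proof}

The ring $K_*(F_1)$ is the tensor algebra of $K_1(F_1)$ modulo the Steinberg relations.  Expand $\sum\sigma_\ell\{s_\ell\}$ as a tensor $\rho$ in the classes of $u_j$, $1-u_j$, and $s_\ell$.  By Lemma \ref{lem:test-field}(a), we can choose a finite set $T\subset F_1-\{0,1\}$ and a finite subgroup $B\subset K_1(F_1)$ such that:
\begin{itemize}
\item $T$ contains $u_1,\dots,u_m$;
\item $B$ contains the classes of the $s_\ell$, of the $z_i$, and of $t$ and $1-t$ for all $t\in T$;
\item in the tensor algebra of $B$, the element $\rho$ lies in the two-sided ideal generated by the tensors $t\otimes(1-t)$ for $t\in T$.
\end{itemize}
Here and below we use the same letter for an element of $F_1^\times$ and for its class in $B$.  None of these choices depends on $\alpha$.

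A \emph{frame of degree $e$} over a field $F\supseteq\Qb$ is a pair $(\Pi,\chi)$, where $\Pi\in K_e(F)$ is a symbol and $\chi\colon B\to F^\times$ is a function, such that
$$x\mapsto\Pi\{\chi(x)\}\ \text{ is additive,}\qquad\Pi\{\chi(t),\chi(1-t)\}=0\ \text{ for all }t\in T.$$
We identify two frames if they have the same $\Pi$ and the same classes $\Pi\{\chi(x)\}$.  A frame defines a ring homomorphism from the tensor algebra of $B$ to $K_*(F)/\Ann(\Pi)$, and this homomorphism kills $\rho$.  Over $F_1$ there are \emph{tautological frames} of degrees $0$ and $4$.  In them $\chi(x)$ represents $x$, and $\Pi$ is $1$ or $\{z_1,\dots,z_4\}$.

\begin{prop}\label{prop:invariants}
Let $e\in\{0,4\}$.  Each triple $(\alpha,g,b)\in\cP$ assigns a class
$$a_b(\Pi,\chi)\in K_{m+1+e}(F)$$
to each frame of degree $e$ over each field $F\supseteq\Qb$.  This assignment is natural in $F$, and it is additive and $\Gamma$-equivariant in the triple.  On the tautological frame its value is $\Pi\sum b_\ell\{s_\ell\}$.
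\end{prop}

\begin{proof}
Let $\pi$ be the Pfister form of $\Pi$.  For each $j$, let $Y_j$ be the smooth projective quadric over $F$ with equation
$$\pi(p_0)=\chi(u_j)\,\pi(p_1)+\chi(1-u_j)\,\pi(p_2),$$
where $p_0,p_1,p_2$ are vectors of length $2^e$.  Its form is a subform of $\pi\otimes\pf{\chi(u_j),\chi(1-u_j)}$ of more than half the dimension.  The latter form is hyperbolic, so $Y_j$ is isotropic and hence rational.  Let $Y_j^\circ\subset Y_j$ be the open set where $\pi(p_0)\pi(p_1)\pi(p_2)\ne0$.  The nonconstant function $\chi(u_j)\pi(p_1)/\pi(p_0)$ is a flat map $Y_j^\circ\to\Aff^1_F-\{0,1\}$.  Put $Y=\prod Y_j$ and $Y^\circ=\prod Y_j^\circ$.  We obtain a flat map
$$f\colon Y^\circ\rightarrow W_{\Qb}.$$
Nonzero values of $\pi$ annihilate $\Pi$.  So over the residue field of any point of $Y^\circ$,
$$\Pi\{f^*u_j\}=\Pi\{\chi(u_j)\},\qquad\Pi\{1-f^*u_j\}=\Pi\{\chi(1-u_j)\}.$$
Since the frame kills $\rho$, over each such residue field we have
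\begin{equation}\label{eq:relation}
\Pi\sum_\ell f^*\sigma_\ell\cdot\{\chi(s_\ell)\}=0.
\end{equation}

We claim that the class
$$A=\Pi\sum_\ell f^*b_\ell\cdot\{\chi(s_\ell)\}\in K_{m+1+e}(F(Y))$$
has zero residue at each point $y\in Y$ of codimension one.  Its residue there is $\Pi\sum\partial_y(f^*b_\ell)\{\chi(s_\ell)\}$.

First let $y\in Y^\circ$.  By flatness, $f(y)$ has codimension at most one.  If $f(y)$ is the generic point, then $\partial_y(f^*b_\ell)=0$.  Otherwise, by (\ref{eq:triple}), $\partial_y(f^*b_\ell)$ is the pullback of $\sigma_\ell\,g_{f(y)}$ multiplied by the ramification index, and the residue vanishes by (\ref{eq:relation}).

Next let $y\notin Y^\circ$, so that some $\pi(p_i)$ vanishes at $y$ on one of the factors $Y_j$.  If $e=4$, then $p_i\neq0$ at $y$, because the locus $p_i=0$ has codimension greater than one.  So $\pi$ is isotropic over $\kappa(y)$, and $\Pi$ vanishes there.  If $e=0$, then $Y_j$ is a conic, and its map to the $u_j$-line has ramification index $2$ at all points over $0$, $1$, and $\infty$.  The valuation at $y$ then takes only even values on $F_0$, so $\partial_y(f^*b_\ell)=0$.  This proves the claim.

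Since $Y$ is smooth, proper, and rational over $F$, the class $A$ comes from a unique element $a_b(\Pi,\chi)\in K_{m+1+e}(F)$.  Changing $\chi$ without changing the frame multiplies its values by elements $c$ with $\Pi\{c\}=0$.  Such $c$ satisfy $c\pi\cong\pi$, so neither $(Y,f)$ nor $A$ changes, up to isomorphism.  Thus $a_b$ is well defined.  Naturality and additivity follow from uniqueness.  The embedding $\Qb\to F$ enters only through the pullback of the $b_\ell$, which gives $\Gamma$-equivariance.

For the tautological frame we may take $\chi(u_j)=u_j$ and $\chi(1-u_j)=1-u_j$ in the equation of $Y_j$.  Taking $p_0=p_1=p_2$ to be a vector with $\pi(p_0)=1$ on each factor gives an $F_1$-point of $Y^\circ$.  Its image under $f$ is the generic point of $W_{\Qb}$, with the given inclusion $F_0\subset F_1$.  All the entries of the symbols in $A$ are units at this point, and evaluating $A$ there gives $\Pi\sum b_\ell\{s_\ell\}$.
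\end{proof}

It remains to produce frames from torsors.  Neither of the next two constructions refers to the embedding $\Qb\to F$.

\begin{lem}\label{lem:finite-group}
There is a subgroup $G$ of a finite product of dihedral groups of order $8$ such that each $G$-torsor over a field $F\supseteq\Qb$ naturally determines a frame of degree $0$, and some $G$-torsor over $F_1$ determines the tautological frame.
\end{lem}

\begin{proof}
Let $D$ be the dihedral group of order $8$, viewed as the central extension of $(\Z/2)^2$ whose class is the product of the two coordinate characters.  Let $B^\vee=\Hom(B,\Z/2)$.  Evaluation at $t$ and $1-t$ gives a map $B^\vee\to(\Z/2)^2$ for each $t\in T$.  Let $G$ be the fiber product of $B^\vee$ and $D^T$ over $((\Z/2)^2)^T$.  Since $B^\vee$ embeds in a power of $D$, so does $G$.

A $B^\vee$-torsor over $F$ is a homomorphism $\chi\colon B\to K_1(F)$.  The obstruction to lifting it to $G$ is the family of classes $\{\chi(t),\chi(1-t)\}$.  So the frames of degree $0$ are exactly the $B^\vee$-torsors that lift to $G$.
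\end{proof}

\begin{lem}\label{lem:connected-group}
There is a central quotient $H$ of a finite product of copies of $SL_2$ such that each $H$-torsor over a field $F\supseteq\Qb$ naturally determines a frame of degree $4$, and some $H$-torsor over $F_1$ determines the tautological frame.
\end{lem}

\begin{proof}
Let $M$ be the kernel of the map
$$\F_2[B\times B]\rightarrow\Lambda^2B/\langle t\wedge(1-t)\mid t\in T\rangle,\qquad(x,y)\mapsto x\wedge y.$$
We regard $M$ as a group of characters of the center of $SL_2^{B\times B}$.  Let $H$ be the quotient of $SL_2^{B\times B}$ by their common kernel.  A torsor under $PGL_2^{B\times B}$ is a family of quaternion algebras, and it lifts to $H$ exactly when their Brauer classes satisfy the relations in $M$.  So an $H$-torsor over $F$ gives an alternating bilinear map
$$Q\colon B\times B\rightarrow K_2(F)$$
whose values are all symbols, with $Q(t,1-t)=0$ for $t\in T$.  Every such map arises from an $H$-torsor.  In particular, the map $Q(x,y)=\{x,y\}$ over $F_1$ does.

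Write the group law of $B$ additively.  By Albert's theorem \cite[Chapter III, Theorem 4.8]{Lam05}, two symbols in $K_2(F)$ whose sum is a symbol have a common slot.  It follows that
\begin{equation}\label{eq:linked}
Q(z,x)\,Q(x,w)=0\qquad\text{for all }x,z,w\in B.
\end{equation}
Let $\nu(x)$ be the Witt class of the Pfister form of $Q(z_1,x)$.  The Witt ring of $F$ is killed by $2$.  Given $x,y\in B$, write $Q(z_1,x)=\{c,x'\}$ and $Q(z_1,y)=\{c,y'\}$.  Then
$$\nu(x)+\nu(y)+\nu(x+y)=\pf{c,x',y'}.$$
Let $P(x,y)=\{c,x',y'\}\in K_3(F)$ be the Arason invariant of this class.  It is a multiple of each of $Q(z_1,x)$, $Q(z_1,y)$, and $Q(z_1,x+y)$ by an element of $K_1(F)$.  The Arason invariant is additive, so
$$P(z_2,x)+P(z_2,y)=P(x,y)+P(x+z_2,y+z_2).$$
Multiply this by $Q(x+y,w)=Q(x,w)+Q(y,w)$.  Both terms on the right are multiples of $Q(z_1,x+y)$, so they are killed, by (\ref{eq:linked}).  Likewise $P(z_2,x)Q(x,w)$ and $P(z_2,y)Q(y,w)$ vanish.  What remains is
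\begin{equation}\label{eq:exchange}
P(z_2,x)\,Q(y,w)=P(z_2,y)\,Q(x,w).
\end{equation}

Put $Q_0=Q(z_1,z_2)$ and $\Pi=Q_0\,Q(z_3,z_4)$.  Choose $\chi(x)\in F^\times$ with $P(z_2,x)=Q_0\{\chi(x)\}$.  The class $\Pi\{\chi(x)\}$ does not depend on this choice.  Applying (\ref{eq:exchange}) once, and then a second time, gives
\begin{align*}
\Pi\{\chi(x)\}&=Q_0\{\chi(z_3)\}\,Q(x,z_4),\\
\Pi\{\chi(x),\chi(y)\}&=Q_0\{\chi(z_3),\chi(z_4)\}\,Q(x,y).
\end{align*}
The first expression is additive in $x$, and the second vanishes for $(x,y)=(t,1-t)$.  Hence $(\Pi,\chi)$ is a frame.  For $Q(x,y)=\{x,y\}$ over $F_1$ we have $P(z_2,x)=\{z_1,z_2,x\}$, and we obtain the tautological frame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Proposition \ref{prop:invariants} and Lemmas \ref{lem:finite-group} and \ref{lem:connected-group} give homomorphisms of $\Gamma$-modules
$$\cP\rightarrow\Inv^{m+1}_{\Qb}(G),\qquad\cP\rightarrow\Inv^{m+5}_{\Qb}(H).$$
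Suppose that $(\alpha,g,b)$ lies in the kernel of one of them.  Evaluating on a torsor that gives the tautological frame, we get $\spe_\xi(\alpha)=0$ by Lemma \ref{lem:test-field}(b).  The kernel is stable under $\Gamma$, so $\spe_\xi(\tau\alpha)=0$ for all $\tau\in\Gamma$.  Thus the projection $\cP\to H^d_{\nr}(X)_\xi$ factors through the image of each homomorphism.  The projection is surjective by Proposition \ref{prop:detection}(a).
\end{proof}

\section{Unramified and motivic cohomology}
\label{sec:infinite}

An invariant is called \emph{unramified} if all of its values are unramified.  For a finite group $G$ and an algebraically closed field $k$ of characteristic zero, Kahn and Nguyen \cite{KN16} construct an exact sequence
\begin{equation}\label{eq:kahn-nguyen}
0\rightarrow\Inv^n_k(G)_{\nr}\rightarrow\Inv^n_k(G)\rightarrow\bigoplus_{(D,\gamma)}\Inv^{n-1}_k(D).
\end{equation}
The sum is finite: $D$ runs over the subgroups of $G$, and $\gamma$ over the homomorphisms $\mu_{\exp G}\to G$ whose image centralizes $D$.  Evaluation on the generic torsor embeds $\Inv^n_k(G)_{\nr}$ in $H^n_{\nr}(k(V)^G,\Z/2)$ for every faithful representation $V$ \cite[Part I, Theorem 12.3]{GMS03}.

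\begin{thm}\label{thm:main}
There are a subgroup $G$ of a finite product of dihedral groups of order $8$, a central quotient $H$ of a finite product of copies of $SL_2$, and integers $n,n'$, such that for every algebraically closed field $k$ of characteristic zero:
\begin{enumerate}[a)]
\item $\Inv^n_k(G)$ is infinite, and so is $H^n_{\nr}(k(V)^G,\Z/2)$ for every faithful representation $V$ of $G$;
\item $\Inv^{n'}_k(H)$ is infinite.
\end{enumerate}
\end{thm}

\begin{proof}
First let $k=\Qb$.  Apply Theorem \ref{thm:transfer} to the threefold of Proposition \ref{prop:threefold}.  This gives (b), and it gives a subgroup $G_1$ of a product of dihedral groups of order $8$ with infinitely many invariants in some degree.  Let $n$ be the least integer such that $\Inv^n_{\Qb}(G)$ is infinite for some subgroup $G\subseteq G_1$.  For this $G$, the last term of (\ref{eq:kahn-nguyen}) is finite.  So $\Inv^n_{\Qb}(G)_{\nr}$ is infinite, which proves (a).

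For general $k$, restrict invariants from fields over $\Qb$ to fields over $k$.  This takes unramified invariants to unramified invariants, so it suffices to see that restriction is injective.  A nonzero invariant over $\Qb$ has a nonzero value over the function field of some $\Qb$-variety $U$.  The map $K_*(\Qb(U))\to K_*(k(U))$ is injective, as one sees by spreading out over a finitely generated subalgebra of $k$ and specializing at a general $\Qb$-point.
\end{proof}

\begin{cor}\label{cor:motivic}
With the notation of Theorem \ref{thm:main}, the motivic cohomology groups
$$H^{n+1}(BG_k,\Z/2(n-1))\qquad\text{and}\qquad H^{n'+1}(BH_k,\Z/2(n'-1))$$
are infinite.
\end{cor}

\begin{proof}
By the Beilinson--Lichtenbaum conjecture \cite{Voevodsky03}, there is an exact triangle $\Z/2(n-1)\to\Z/2(n)\to\cH^n[-n]$ of complexes of Zariski sheaves on smooth $k$-schemes.  On a smooth approximation to $BG$, it gives an exact sequence
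$$H^n_{\et}(BG_k,\Z/2)\rightarrow H^0(BG_k,\cH^n)\rightarrow H^{n+1}(BG_k,\Z/2(n-1)).$$
The first group is finite, and the second is $\Inv^n_k(G)$.  The same argument applies to $H$.
\end{proof}

\end{document}
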